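\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Four}{\mathrm{Four}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tZ}{\widetilde{Z}}

\title{The monodromy of rank-$3$ Hecke eigensheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider any curve of genus $g\geq 4$ and any irreducible rank-$3$ local system on it without self-twist. We prove that, on bundles of degree $\pm g$ modulo $3$, the monodromy group of the associated Hecke eigensheaf contains the full special linear, special orthogonal or symplectic group. No genericity is assumed, and the local system may have finite monodromy. In large characteristic it follows that the values of the corresponding cusp forms on $\mathrm{GL}_3$ have Gaussian moments as the constant field grows. This is the random wave conjecture in that regime.
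\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a compact Riemann surface of genus $g\geq4$ with canonical bundle $K$, and $\Bun^d$ is the stack of rank-$3$ bundles of degree $d$ on $X$. To an irreducible rank-$3$ local system $\sigma$ the geometric Langlands correspondence attaches a Hecke eigensheaf $\Aut_\sigma$ \cite{L1,FGV,Ga}. On the locus of very stable bundles, those without non-zero nilpotent Higgs field, $\Aut_\sigma$ is a shifted local system $\Vv$ of rank
\[
R=2^{3g-3}\,3^{5g-5}.
\]
We fix $d$, write $V$ for a fiber of $\Vv$ over $\Bun^d$, and denote by $\Gamma\subset \mathrm{GL}(V)$ the monodromy group and by $G_\sigma$ its Zariski closure.

The problem considered here is to determine $G_\sigma$. Over a finite field the trace function of $\Vv$ is a cusp form, and $G_\sigma$ governs the distribution of its values. The random wave conjecture of Berry \cite{Be} and Hejhal--Rackner \cite{HR} predicts that the values of a cusp form are Gaussian. Its function field analogue, for large constant field, asks that $G_\sigma$ be a full classical group. It concerns each individual form, so a statement for generic $X$ or generic $\sigma$ does not answer it.

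The characteristic cycle of $\Aut_\sigma$ was conjectured by Laumon \cite{L1} and determined by Gaitsgory and Raskin \cite{GR1}. Donagi, Pantev and Simpson \cite{DPS} described the eigensheaves of rank $2$ in genus $2$, and Sawin \cite{Sa} used characteristic cycles to bound the values of forms on $\mathrm{GL}_2$. The passage from monodromy to moments is due to Deligne and Katz \cite{De,Ka}. We know of no published computation of $G_\sigma$ in rank $3$.

\bigskip

We start with the local monodromy along one component of the wobbly locus, the complement of the very stable locus. Suppose that $d\equiv-g \pmod 3$ and write $d=3b+2g-3$. The bundles containing a line subsheaf of degree $b$ form an irreducible divisor $Z\subset\Bun^d$. By a \emph{meridian} of a prime divisor we mean the image in $\Gamma$ of a small loop around a general point of it. Let $T$ be a meridian of $Z$. Let $\Gamma_Z\subset\Gamma$ be the monodromy group of a punctured tubular neighborhood of a small dense open subset of $Z$, with base point chosen so that $T$ is central in $\Gamma_Z$.

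\begin{theorem}\label{thm1}
Let $\sigma$ be irreducible and let $d\equiv -g\pmod 3$.
\begin{enumerate}
\item We have $\rk(T-1)\leq 2R/3^{g-1}$.
\item For every prime divisor $W$ along which $\Vv$ is ramified, including $W=Z$, some meridian of $W$ acts trivially on both $(T-1)V$ and $(T-1)V^\vee$.
\item The subspace $V^T\cap(T-1)V$ is non-zero, and it is the unique maximal proper $\Gamma_Z$-submodule of $V^T$.
\end{enumerate}
\end{theorem}

The point of (2) is that the conormal direction to $Z$ is a nilpotent Higgs field. Its Hitchin flows preserve the vanishing cycles, and they carry a general point of $Z$ to an unstable bundle, which lies on every wobbly divisor.

\bigskip

These properties determine the group. A \emph{self-twist} of $\sigma$ is a non-trivial rank-one local system $\chi$ with $\sigma\otimes\chi\cong\sigma$. We call $\sigma$ \emph{essentially self-dual} if $\sigma^\vee\cong\sigma\otimes\chi$ for some $\chi$ of rank one.

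\begin{theorem}\label{thm2}
Let $\sigma$ be irreducible without self-twist and let $d\equiv\pm g\pmod3$. The derived group of $G_\sigma^\circ$ is $\mathrm{SO}(V)$ or $\mathrm{Sp}(V)$ if $\sigma$ is essentially self-dual, and $\mathrm{SL}(V)$ otherwise.
\end{theorem}

The condition on self-twists is necessary, see Section 5.

\bigskip

Finally we turn to cusp forms. Let $X_0$ be a smooth projective geometrically connected curve of genus $g$ over $\FF_q$, and let $\sigma_0$ be a geometrically irreducible $\ell$-adic local system of rank $3$ on $X_0$. Let $f_m$ be the unramified cuspidal eigenform on $\mathrm{GL}_3$ attached to $\sigma_0$ over $\FF_{q^m}$, viewed as a complex function on rank-$3$ bundles.

\begin{theorem}\label{thm3}
There is a constant $p_0(g)$ with the following property. Suppose that $\FF_q$ has characteristic at least $p_0(g)$, that $\sigma_0$ has no geometric self-twist and that $d\equiv\pm g\pmod 3$. Then there is a dense open subset $U$ of the moduli space of stable bundles of degree $d$ such that, for $0<2k<R$,
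\[
\lim_{m\to\infty}\frac{\langle |f_m|^{2k}\rangle}{\langle |f_m|^2\rangle^k}=
\begin{cases}
(2k-1)!! & \text{if $\sigma_0$ is geometrically essentially self-dual,}\\
k! & \text{otherwise.}
\end{cases}
\]
Here $\langle\cdot\rangle$ is the average over $U(\FF_{q^m})$.
\end{theorem}

These are the moments of a real and of a complex Gaussian variable, respectively.

The results fall short of the general problem. They cover the degrees prime to $3$ when $3\nmid g$, and the degrees divisible by $3$ when $3\mid g$. We do not treat the other degrees, genus $2$ and $3$, or rank at least $4$, and we do not decide between $\mathrm{SO}$ and $\mathrm{Sp}$. Section 5 contains some examples.

\section{Proof of Theorem 1.1}

We use the following known facts.

\begin{itemize}
\item[(A)] \cite{FGV,Ga} The sheaf $\Aut_\sigma$ is perverse and irreducible on each $\Bun^d$, with Verdier dual $\Aut_{\sigma^\vee}$. We have $\Aut_{\sigma\otimes\chi}\cong\Aut_\sigma\otimes\det^*\chi$, where $\chi$ is regarded as a local system on $\Pic(X)$. The pull-back of $\Aut_\sigma$ under $(L,E)\mapsto L\otimes E$ is the external product of a rank-one local system and $\Aut_\sigma$.
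\item[(B)] \cite{GR1,GR2} The characteristic cycle of $\Aut_\sigma$ is the cycle of the scheme-theoretic zero fiber of the Hitchin map. The irreducible Hecke eigensheaf with eigenvalue $\sigma$ is unique. In particular $E\mapsto E^\vee$ exchanges $\Aut_\sigma$ and $\Aut_{\sigma^\vee}$.
\item[(C)] \cite{L2} The nilpotent cone is Lagrangian. Hence, at a general point of an irreducible substack of $\Bun^d$, every nilpotent Higgs field is conormal to that substack.
\end{itemize}

The Hitchin map is given by $g$ linear, $3g-3$ quadratic and $5g-5$ cubic forms. So the zero section has multiplicity $R$ in its zero fiber, and $\Aut_\sigma$ is the intermediate extension of a local system of rank $R$. We also use that the stack of injections of a line bundle into a vector bundle, with fixed rank and degrees, is irreducible \cite{L1}.

\subsection{The divisor $Z$}

Consider pairs $(\xi,Q)$, where $\xi$ is a line bundle of degree $b$ and $Q$ is a rank-$2$ bundle of degree $2b+2g-3$. Then $\chi(\xi,Q)=-1$. Let $B$ be the dense open substack where $Q$ is stable, $\Hom(\xi,Q)=0$, and the generator $\varphi$ of the line $\Hom(Q,\xi K)$ is surjective. Let $\tZ\to B$ be the vector bundle with fiber $\Ext^1(Q,\xi)$. It parameterizes extensions
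\[
0\longrightarrow\xi\longrightarrow E\longrightarrow Q\longrightarrow0,
\]
and so has a map $i:\tZ\to\Bun^d$ with dense image in $Z$. We regard $\varphi$ as a nilpotent Higgs field on $E$.

\begin{lemma}\label{divisor}
The map $i$ is unramified of codimension one, with conormal line spanned by $\varphi$. A general $E\in Z$ has exactly one line subsheaf of degree $b$.
\end{lemma}

\begin{proof}
The relative tangent complex of $i$ is $R\Hom(\xi,Q)$, which gives the first assertion. Let $\xi'\subset E$ be the saturation of a line subsheaf of degree $b$. Then $\chi(\xi',E/\xi')<0$, so there is a non-zero map $E/\xi'\to\xi'K$. By (C) the resulting Higgs field is proportional to $\varphi$. Thus $\xi'=\xi$.
\end{proof}

\noindent{\em Proof of (1):}
A general bundle $E'$ of degree $d+1$ has exactly $3^g$ line subbundles of degree $b$ \cite{Ox}. A general pencil of hyperplanes in a fiber $E'_x$ defines, by elementary transformation, a Hecke line $\PP^1\to\Bun^d$. The universal Hecke line is smooth over $\Bun^d$. So our line avoids any given closed substack of codimension two and is transversal to the wobbly divisors. In particular it consists of stable bundles. Each of the $3^g$ subbundles is contained in one member of the pencil. By Lemma \ref{divisor} the line meets $Z$ in at least $3^g$ distinct points.

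The cotangent bundle $\Omega$ of the moduli space has rank $9g-8$ and has degree $-6$ on a Hecke line \cite{Su}. Hence the $9g-8$ components of the Hitchin map cut out a finite scheme of length $6R$ in $\PP(\Omega|_{\PP^1})$. Over each point of $Z$ its length is the multiplicity of the conormal variety of $Z$ in the nilpotent cone. By (B) this is $\rk(T-1)$. Therefore $3^g\,\rk(T-1)\leq6R$. \qed

\subsection{The Hitchin flows}

Put $P=\ker\varphi\subset Q$, a line bundle of degree $b-1$. There is an exact sequence
\[
H^1(K^{-1})\xrightarrow{\ \varphi\ }\Ext^1(Q,\xi)\longrightarrow H^1(\xi P^{-1})\longrightarrow0.
\]
A \emph{leaf} of $\tZ$ is a coset of the image of $H^1(K^{-1})$ in a fiber of $\tZ\to B$.

\begin{lemma}\label{leaves}
A general leaf contains an unstable bundle. It also contains a bundle with a line subsheaf $\xi'\not\cong\xi$ of degree $b$.
\end{lemma}

\begin{proof}
The line bundle $\xi P^{-1}$ is general of degree $1$, so $h^1(\xi P^{-1})=g-2$. Secant varieties of curves have the expected dimension. Hence a general class in $H^1(\xi P^{-1})$ is a sum of $r=\lceil (g-2)/2\rceil$ classes, each represented by a simple pole at one point. Lift their polar parts from $\xi P^{-1}$ to $\xi\otimes Q^\vee$. We obtain a class in the corresponding leaf which vanishes on a subsheaf $Q'\subset Q$ of colength at most $r$. So $Q'$ lifts to the extension $E$. As $g\geq4$, we have $3r<2g-3$, and therefore $\mu(Q')>\mu(E)$.

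By Nagata's bound \cite{Na}, $Q$ has a line subbundle of degree at least $(\deg Q-g)/2\geq b$. So it has a line subsheaf $\xi'$ of degree $b$, and $\xi'\not\cong\xi$ because $\Hom(\xi,Q)=0$. Since $\deg P<b$, the map $\varphi$ is non-zero on $\xi'$. It follows that $H^1(K^{-1})\to\Ext^1(\xi',\xi)$ is surjective. Hence $\xi'$ lifts to some member of the leaf.
\end{proof}

Set $F=\Aut_\sigma\oplus\Aut_{\sigma^\vee}$. On a smooth chart of $\Bun^d$, a germ of $\tZ$ is a smooth hypersurface $\{x=0\}$. Let $\tZ^\circ\subset\tZ$ be the dense open substack on which the sheaf of vanishing cycles $\phi_xF$ is lisse. It does not depend on the choices.

\begin{lemma}\label{flow}
The substack $\tZ^\circ$ is a union of leaves.
\end{lemma}

\begin{proof}
For $\nu\in H^1(K^{-1})$ consider the Hitchin Hamiltonian $\theta\mapsto\frac12\langle\mathrm{tr}\,\theta^2,\nu\rangle$. Extend it locally to a fiberwise quadratic function $h$ on the cotangent bundle of the chart. Then $h$ vanishes on $SS(F)$ and on the conormal bundle $\Lambda$ of $\{x=0\}$. So its Hamiltonian vector field is tangent to $\Lambda$. At the covector $\varphi$ this field lifts the translation of the extension class by $\varphi\nu$.

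The singular support of the microlocalization of $F$ along $\{x=0\}$ is contained in the normal cone of $SS(F)$ along $\Lambda$ \cite[Theorem 6.4.1]{KS}. On this cone $dh$ vanishes. Thus the microlocalization is locally constant along the Hamiltonian flow. It is monodromic, and $\phi_xF$ is its restriction to the section $dx$ of $\Lambda$ \cite[\S8.6]{KS}. Hence the complement of $\tZ^\circ$ is invariant under all the translations by $\varphi\nu$.
\end{proof}

\noindent{\em Proof of (2):}
Take a general leaf. It lies in $\tZ^\circ$ by Lemma \ref{flow}. We claim that at some point $z$ of it, $W$ has a local branch different from $\{x=0\}$.

By (A), $W$ is invariant under twisting by line bundles of degree zero. On the stack of bundles with a fixed determinant it is therefore cut out by a generalized theta function of positive level \cite{BL}. Such a function vanishes at all unstable bundles. So for $W\neq Z$ we take for $z$ the first point of Lemma \ref{leaves}.

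For $W=Z$ we take the second one. The injection $\xi'\to E$ deforms to general points of $\tZ$. By the uniqueness in Lemma \ref{divisor}, their images do not lie on the branch $\{x=0\}$ defined by $\xi$. This proves the claim.

Now consider the variation map $\phi_xF\to\psi_xF$ in the lowest cohomological degree. The stalk of the target at $z$ is the space of sections of $\Vv\oplus\Vv^\vee$ on the Milnor fiber $\{x=\varepsilon\}$, with the ramification locus removed. At a nearby general point of $\{x=0\}$ the image of the variation is $(T-1)(V\oplus V^\vee)$. As $\phi_xF$ is lisse at $z$, every vector of this image extends to such a section. For small general $\varepsilon$, the Milnor fiber meets the other branch of $W$ transversally at general points. So it contains a meridian of $W$, and this meridian fixes $(T-1)(V\oplus V^\vee)$. Since all meridians of $Z$ are conjugate, the choice of $T$ is immaterial. \qed

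\subsection{Laumon's construction}

For $k=1,2$ consider coherent sheaves $M_k$ of generic rank $k$ with $\Hom(M_k,K^k)=0$. Over their moduli stack we have dual vector bundles $\Ee_k$ and $\Ee_k^\vee$, with fibers $\Hom(K^{k-1},M_k)$ and $\Ext^1(M_k,K^k)$. Let $j:\Ee_k^0\hookrightarrow\Ee_k$ be the locus of injective maps. A point of $\Ee_k^\vee$ is an injection $K^k\to M_{k+1}$ with cokernel $M_k$. In this way $\Ee_2^0$ is an open substack of $\Ee_1^\vee$.

Fix $\delta=\deg M_1$. Laumon's sheaf pulls back to an irreducible perverse sheaf $F_1$ on $\Ee_1^0$. Where $M_1$ is a line bundle, $F_1$ comes from the symmetric power $\sigma^{(\delta)}$ on $X^{(\delta)}$. Define
\begin{align*}
F_2&=\Four(j_!F_1)|_{\Ee_2^0}, & F_3&=\Four(j_!F_2),\\
S_2&=\Four(j_{!*}F_1)|_{\Ee_2^0}, & S_3&=\Four(j_{!*}S_2).
\end{align*}
All these sheaves are equivariant under scaling.

\begin{itemize}
\item[(D)] \cite[\S\S2, 4, 9]{FGV} In every degree, on the locus where $M_3$ is locally free, $F_3$ is the pull-back of $\Aut_\sigma$ shifted by $\dim\Ee_2^\vee-\dim\Bun^d$.
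\end{itemize}

In our degrees the extensions by zero need not be clean, so we must distinguish $F_k$ from $S_k$.

\begin{lemma}\label{support}
If $\delta\geq4g-3$ is odd, then $S_2$ is irreducible with full support.
\end{lemma}

\begin{proof}
It suffices to show that the irreducible sheaf $\Four(j_{!*}F_1)$ has full support. Consider the stratum of $X^{(\delta)}$ formed by the divisors $2A+D$, with $\deg A$ fixed. Near a general point of it, $\sigma^{(\delta)}$ is the external product of a local system and of copies of $\sigma^{(2)}$. The latter is ramified along the diagonal. So the conormal variety of the stratum lies in the singular support. The Fourier transform identifies singular supports \cite[Theorem 5.5.5]{KS}. Hence the support contains the extensions of $M_1=\mathcal O(2A+D)$ by $K$ with class in the span of $A$. These are the extensions to which $L=M_1(-A)$ lifts.

Equivalently, consider triples formed by a line subbundle $L\subset M_2$ of fixed degree, a divisor $D\in|KL^2(\det M_2)^{-1}|$, and a map $s:K\to M_2$ not factoring through $L$. They form an irreducible family. Indeed, they are given by the zero divisor $A$ of $K\to M_2/L$, by $D$, and by a class in $\Ext^1(\mathcal O_A,L)$. By the above, the support contains $(M_2,s)$ for all such triples.

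By Pal and Pauly \cite[Theorems 1.1 and 1.3]{PP}, bundles $M_2$ of odd degree carrying such a pair $(L,D)$ fill an irreducible wobbly divisor for $\deg D=1$, and another for $\deg D=3$. The two are distinct, since their classes $4^{g-1}g$ and $4^{g-2}\binom g3$ differ. We have $\chi(K,M_2)=\delta-4g+4\geq1$ and $\deg L<\deg M_2/L$. So $\chi(K,M_2)>\max(0,\chi(K,L))$. After a general twist, a general $s$ therefore does not factor through $L$. The support is irreducible and contains two distinct divisors of $\Ee_1^\vee$, so it is everything.
\end{proof}

Let $\mathcal H$ be the cohomology sheaf of $\Aut_\sigma$ in degree $-\dim\Bun^d$. It is the underived direct image of $\Vv$.

\begin{lemma}\label{split}
For general $(\xi,Q)\in B$ the stalk of $\mathcal H$ at $\xi\oplus Q$ is non-zero.
\end{lemma}

\begin{proof}
By (A) and (B) we may compute with $\Aut_{\sigma^\vee}$ at $K^2\oplus M_2$, where $M_2=Q^\vee\otimes\xi K^2$. Here $\Hom(M_2,K^2)=0$, $\Hom(K,M_2)=\CC\varphi$ and $\delta=4g-3$. Thus $\Ee_2$ is a line bundle. By Lemma \ref{support}, the general stalk of $F_2$ in degree $-\dim\Ee_2$ is non-zero. The sheaf $F_2$ is constant along the punctured fibers. On a line, the Fourier transform of $j_!\CC[1]$ is $Rj_*\CC[1]$, whose stalk at the origin is non-zero in degree $-1$. So $F_3$ has non-zero cohomology in degree $-\dim\Ee_2^\vee$ at a general point of the zero section. Now apply (D).
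\end{proof}

\noindent{\em Proof of (3):}
Say that a complex in perverse degrees $\leq0$ has \emph{head} $S$ if its ${}^p\!H^0$ has a unique maximal proper subobject, the quotient is $S$, and $S$ occurs only once as a constituent of ${}^p\!H^0$. This property is preserved by the Fourier transform. By adjunction it is preserved by $j_!$, with $S$ replaced by $j_{!*}S$. It is also preserved by restriction to an open substack on which $S\neq0$, since subobjects of the restriction are restrictions of subobjects.

After twisting $\xi$ to $K^2$, the stack $\tZ$ becomes the product of a Picard stack and an open substack of $\Ee_2^\vee$, with $\delta=8g-9$. By (A) the first factor only contributes a rank-one local system, which we omit from the notation. Lemma \ref{support} and (D) show that the perverse sheaf $i^*\Aut_\sigma[-1]$ has head $S_3$. The same applies to $\sigma^\vee$. By duality, $i^!\Aut_\sigma[1]$ has $S_3$ as its unique irreducible subobject.

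Consider the Gysin map
\[
\gamma:i^*\Aut_\sigma[-1]\longrightarrow i^!\Aut_\sigma[1].
\]
At a general point it is the natural map $V^T\to V/(T-1)V$. It is non-zero by (1). Its image has $S_3$ both as unique irreducible quotient and as unique irreducible subobject, and contains $S_3$ only once. So the image is $S_3$, and $S_3$ has full support. On restricting to a dense open substack we find that $V^T\cap(T-1)V$ is the unique maximal proper submodule of $V^T$.

Suppose that it vanishes, so that $i^*\mathcal H$ is generically the irreducible local system underlying $S_3$. The sheaf $i^*\mathcal H$ is equivariant under scaling the fibers of $\tZ\to B$. Its stalk at the origin of a fiber is therefore its space of sections on that fiber. This stalk injects into the nearby stalks, because $\mathcal H$ is the direct image of $\Vv$. By Lemma \ref{split} our local system has non-zero invariants along a general fiber. Being irreducible, it is constant along the general fiber. Then $j_{!*}S_2$ is supported on the zero section over a dense open substack of $B$, contrary to Lemma \ref{support}. \qed

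\begin{remark}\label{recover}
The restriction of $\Aut_\sigma$ to $\Bun^d$ determines $S_3$, hence $S_2$ and $\sigma^{(\delta)}$. The restriction of $\sigma^{(\delta)}$ to a general curve $x\mapsto x+D$ is generically a multiple of $\sigma$. So $\Vv$ determines $\sigma$.
\end{remark}

\section{Proof of Theorem 1.2}

By (B) we may assume that $d\equiv-g\pmod3$. Put $\rho=\rk(T-1)$, so that $\rho\leq2R/27$. Let $\Gamma_0\subset\Gamma$ be the subgroup generated by all meridians. The determinant identifies $\pi_1(\Bun^d)$ with $H_1(X,\ZZ)$ \cite{AB}, so $\Gamma/\Gamma_0$ is a quotient of this abelian group. The map $\det:\tZ\to\Pic^d(X)$ is surjective with irreducible fibers. Hence
\begin{equation}\label{generate}
\Gamma=\Gamma_0\,\Gamma_Z.
\end{equation}

\begin{lemma}\label{irred}
The group $\Gamma_0$ acts irreducibly on $V$.
\end{lemma}

\begin{proof}
The group $\Gamma$ is irreducible by (A). If $\Gamma_0$ is reducible, the semisimple $\Gamma/\Gamma_0$-module $\End_{\Gamma_0}(V)$ contains a non-trivial character $\chi$. Then $\Vv\cong\Vv\otimes\det^*\chi$. By (A) and Remark \ref{recover}, $\chi$ is a self-twist of $\sigma$.
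\end{proof}

\begin{lemma}\label{primitive}
There is no decomposition $V=B_1\oplus\dots\oplus B_t$ into $t\geq2$ non-zero subspaces permuted by $\Gamma$.
\end{lemma}

\begin{proof}
Suppose there is one. For an orbit $O$ of $T$ on the summands, let $V_O$ be the sum of its members. Then $V^T=\bigoplus V_O^T$. By Theorem \ref{thm1}(3) this $\Gamma_Z$-module is indecomposable. So $\Gamma_Z$ permutes transitively the orbits with $V_O^T\neq0$. We have $\dim V_O^T\leq\dim V_O/|O|$ and $\dim V^T>R/2$. Hence each of these orbits is a single summand.

Since $V^T\cap(T-1)V\neq0$, the element $T$ is non-trivial on one of these summands, and so on all of them. On every other orbit $T-1$ is invertible. Therefore $(T-1)V$ contains a non-zero vector of every $B_i$.

By Theorem \ref{thm1}(2), each ramification divisor has a meridian preserving every $B_i$. Its conjugates do so as well. This contradicts Lemma \ref{irred}.
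\end{proof}

The group $G_\sigma$ is reductive. Let $\g=\g_1\oplus\dots\oplus\g_s$ be the decomposition of its derived Lie algebra into simple ideals. By Lemma \ref{primitive} and Clifford theory, $V$ is $\g$-isotypic:
\[
V=V_1\otimes\dots\otimes V_s\otimes V_0,
\]
with $V_i$ a faithful irreducible $\g_i$-module and $V_0$ a multiplicity space.

Let $N\in\g$ be the logarithm of the unipotent part of $T$. It is non-zero by Theorem \ref{thm1}(3), and $NV\subset(T-1)V$. Theorem \ref{thm1}(2) with $W=Z$ gives a conjugate $T'$ of $T$ acting trivially on $NV$. The corresponding conjugate $N'$ of $N$ satisfies
\begin{equation}\label{product}
N'N=0\quad\text{in }\End(V).
\end{equation}

\begin{lemma}
The Lie algebra $\g$ is simple and acts irreducibly on $V$.
\end{lemma}

\begin{proof}
Write $N=\sum N_i$ and $N'=\sum N_i'$. Decomposing each $\End(V_i)$ into scalars and traceless matrices, we get from \eqref{product}
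\[
N_i'\otimes N_j+N_i\otimes N_j'=0\qquad(i\neq j).
\]
Suppose that at least two of the $N_i$ are non-zero. Then $N_i'=c_iN_i$ for all $i$, with $c_i+c_j=0$ whenever $i\neq j$ and $N_i,N_j\neq0$. As $N'\neq0$, we may assume that $N=N_1+N_2$ and $N'=c(N_1-N_2)$ with $c\neq0$. Now \eqref{product} gives $N_1^2=N_2^2=0$.

The centralizer of $T'$ in $\Gamma$ fixes $N'$ and permutes the ideals. So it fixes $N$ up to sign and preserves $NV\subset V^{T'}$. It acts irreducibly on the quotient of $V^{T'}$ by $V^{T'}\cap(T'-1)V$, which has dimension at least $R-2\rho>\dim NV$. Hence
\[
NV\subset V^{T'}\cap(T'-1)V\subset N'V.
\]
Comparing dimensions gives $NV=N'V$, so $N'^2=0$ by \eqref{product}. But $N'^2=-2c^2N_1N_2\neq0$.

We may thus assume that $N\in\g_1$. Write $V=V_1\otimes V'$, so that $NV=NV_1\otimes V'$. The only simple ideal which does not preserve $NV$ is $\g_1$. An element of $\Gamma$ acting trivially on $NV$ therefore normalizes $\g_1$. It is a tensor product of operators, and its factor on $V'$ is a scalar. In particular it normalizes all the ideals.

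By Theorem \ref{thm1}(2), $\Gamma_0$ normalizes all the ideals. Since $\Gamma_Z$ fixes $N$, it follows from \eqref{generate} that $\Gamma$ normalizes $\g_1$. So $\Gamma$ acts on $\End(V')$, and all meridians act trivially there. Lemma \ref{irred} now gives $\dim V'=1$.
\end{proof}

The pairs $([Y'],[Y])\in\PP(\g)\times\PP(\g)$ with $Y'Y=0$ on $V$ form a closed invariant subset, which is non-empty by \eqref{product}. It contains a Borel-fixed point. So the highest root vector has square zero on $V$, and the highest weight of $V$ takes the value $1$ on the coroot of the highest root. Apart from the standard representations of $\mathfrak{sl}$, $\mathfrak{so}$, $\mathfrak{sp}$ and their duals, this leaves the three cases below.

We exclude them using $R=2^{3g-3}3^{5g-5}\geq1944^3$. Recall that a prime power dividing $\binom uk$ is at most $u$. Recall also that if two consecutive integers have no prime factor other than $2$ and $3$, then both are at most $9$.

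\begin{itemize}
\item {\em Spin representations, and exceptional representations of dimension $7$, $26$, $27$ or $56$.} These are impossible, since $R>56$ is not a power of $2$.
\item {\em $\Lambda^k\CC^u$ or its dual, with $2\leq k\leq u/2$.} Here $R=\binom uk\leq u^2$, which forces $k=2$. Then $u(u-1)=2R$, so $u\leq9$, a contradiction.
\item {\em The $k$-th fundamental representation of $\mathfrak{sp}_u$, with $2\leq k\leq u/2$.} Here
\[
R=\frac{u+2-2k}{u+2}\binom{u+2}k\leq(u+2)^3.
\]
So $u\geq1942$, and hence $k\leq3$. For $k=3$ we get $(u+1)u(u-4)=6R$, so $u\leq8$. For $k=2$ we get $(u+1)(u-2)=2R$. Both factors are then divisible by $3$, and $(u+1)/3\leq9$. Both conclusions are absurd.
\end{itemize}

Thus $\g$ is $\mathfrak{sl}(V)$, $\mathfrak{so}(V)$ or $\mathfrak{sp}(V)$. If $\sigma$ is essentially self-dual, then $V^\vee$ is a twist of $V$ by (A), so $\g\neq\mathfrak{sl}(V)$.

Conversely, if $\g\neq\mathfrak{sl}(V)$, then $V\cong V^\vee\otimes\eta$ for a character $\eta$ of $\Gamma$. The eigenvalue $1$ of $T$ has multiplicity greater than $R/2$, so $\eta(T)=1$. Hence the isomorphism carries $(T-1)V$ onto $(T-1)V^\vee\otimes\eta$. By Theorem \ref{thm1}(2), $\eta$ is trivial on all meridians, so $\eta=\det^*\chi$ for some $\chi$. Remark \ref{recover} gives $\sigma\cong\sigma^\vee\otimes\chi$. \qed

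\section{Proof of Theorem 1.3}

We first transport Theorem \ref{thm2} to large characteristic, using the stratification method of Katz and Laumon \cite[\S3]{KL}.

\begin{lemma}\label{charp}
Theorem \ref{thm2} holds for $\ell$-adic local systems on curves of genus $g$ over $\overline{\FF}_p$, for all $p\geq p_0(g)$.
\end{lemma}

\begin{proof}
By (A) it suffices to treat one large $d$ in each residue class. Choose a scheme $Y$ of finite type over $\ZZ$ carrying a family which contains all smooth curves of genus $g$. Over $Y$ choose a smooth chart $S$, with geometrically irreducible fibers, of the part of $\Ee_2^\vee$ where $M_3$ is stable. Pulling back to a geometric fiber of $S\to Y$ does not change the monodromy group.

We compute $F_3|_S$ with the homogeneous Fourier transform \cite{L3}, which needs no additive character and is defined over any base. Then $F_3|_S$ is obtained from $\sigma^{\boxtimes\delta}$ by finitely many pull-backs, direct images with compact support, cones and direct summands. The underlying diagram is independent of $\sigma$, and the construction commutes with base change.

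Apply resolution of singularities at the generic points of characteristic zero, spread out, and use noetherian induction. After inverting an integer and replacing $Y$ by a union of strata smooth over $\ZZ$, we obtain stratifications of the diagram with the following properties. All strata are smooth over $Y$. The maps of strata along which we push forward, and the open stratum $S^\circ\to Y$ of $S$, have smooth compactifications with relative normal crossing boundary. Let $p_0(g)$ exceed the inverted primes.

A curve over $\overline{\FF}_p$ with $p\geq p_0(g)$ lifts to a point of $Y$ with values in the Witt vectors, and $\sigma$ extends to the lifted curve. The specialization map of fundamental groups is surjective. So irreducibility, the existence of self-twists and essential self-duality are the same on the two geometric fibers.

Over this base of mixed characteristic, lisse sheaves on the strata are tame along the boundary, by Abhyankar's lemma. Each operation above therefore preserves lisseness along the strata. In particular $F_3$ is lisse on $S^\circ$. By the specialization theorem for the tame fundamental group \cite[XIII]{SGA}, its monodromy groups on the two geometric fibers agree. Theorem \ref{thm2} applies to the generic fiber.
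\end{proof}

Choose $U$ so that $\Vv$ is lisse on it. The function $f_m$ is proportional to the trace function of $\Vv$ \cite{FGV}. The sheaf $\Vv$ is geometrically irreducible and mixed up to a constant twist, so we can normalize it to be pure of weight zero. Then $|f_m|^{2k}$ is the trace function of $(\Vv\otimes\Vv^\vee)^{\otimes k}$. By the Lefschetz formula and Deligne's theorem \cite{De}, its average is the trace of Frobenius on the geometric invariants, up to $O(q^{-m/2})$.

By Lemma \ref{charp} the geometric monodromy group contains $\mathrm{SL}(V)$, $\mathrm{SO}(V)$ or $\mathrm{Sp}(V)$, and the arithmetic monodromy group normalizes this subgroup. For $2k<R$, classical invariant theory gives a basis of its invariants in $(V\otimes V^\vee)^{\otimes k}$. For $\mathrm{SL}(V)$ the basis is indexed by the $k!$ permutations of $k$ letters. In the other two cases it is indexed by the $(2k-1)!!$ perfect matchings of $2k$ letters. The normalizer fixes all these tensors. The theorem follows. \qed

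\section{Examples}

\subsection{Genus $4$}
Here $R=2^93^{15}$, and Theorem \ref{thm2} applies to all degrees prime to $3$. Take $d=5$ and $b=0$. Then $\xi P^{-1}$ has degree $1$ and $h^1(\xi P^{-1})=2$. A general leaf contains a bundle with a rank-$2$ subsheaf of degree $4$, which is the unstable point of Lemma \ref{leaves}.

\subsection{Eigenvalues with finite monodromy}
The group $\pi_1(X)$ surjects onto $A_5\subset\mathrm{SO}_3(\CC)$ and onto $\mathrm{PSL}_2(\FF_7)\subset\mathrm{SL}_3(\CC)$. Both groups are perfect, so the resulting local systems have no self-twist. Only the first is essentially self-dual. In degree $\pm g$ the first eigensheaf has orthogonal or symplectic monodromy, and the second has monodromy containing $\mathrm{SL}_R$.

\subsection{Eigenvalues with a self-twist}
Let $\sigma\cong\sigma\otimes\chi$ with $\chi\neq1$. Then $\chi$ has order $3$, and $\Vv\cong\Vv\otimes\det^*\chi$ by (A). So $\Vv$ is induced from a cover of degree $3$, and $G_\sigma^\circ$ is reducible. The hypothesis of Theorem \ref{thm2} therefore cannot be dropped.

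\end{document}
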